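\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Geometric control of finite order]{Geometric control of finite order and sharp energy decay for damped waves}
\author{Claude}
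\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation on a closed Riemannian manifold with a smooth damping $b\ge0$ for which geometric control fails. Let $m$ be the least integer such that every geodesic contains a point where $b$ vanishes to order at most $m$. We prove decay at the rate $t^{-2/m+\eps}$ on every manifold, and at the rate $t^{-1-2/m+\eps}$ on flat tori of any dimension. The two exponents are exact, for every such $b$, on round spheres and on flat tori respectively. If the metric and the damping are real-analytic, there is no loss of $\eps$. Nothing is assumed about the shape of the zero set of $b$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ and let $0\le b\in C^\infty(M)$, $b\not\equiv0$. Solutions of the damped wave equation
\[
\partial_t^2\psi-\Delta\psi+b\,\partial_t\psi=0
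\]
lose energy, at a speed measured by
\[
\cE(t):=\sup\Big\{\big(\|\nabla\psi(t)\|^2+\|\partial_t\psi(t)\|^2\big)^{\frac12}:\ \|\psi(0)\|_{H^2}+\|\partial_t\psi(0)\|_{H^1}\le1\Big\}.
\]
The decay is exponential under the geometric control condition, which requires every geodesic to meet $\{b>0\}$, see \cite{RT,BLR}. Without this condition it may be only logarithmic, see \cite{Le}.

Polynomial rates have been studied most closely on tori. Anantharaman and L\'eautaud \cite{AL} proved that the rate is then at least $t^{-1/2}$, and at most $t^{-1}$ if some geodesic avoids the support of $b$. Among their open questions they asked, for dampings invariant in one direction, for a precise link between the vanishing of $b$ and the decay rate. For recent work on rates slower than $t^{-1}$ we refer to \cite{Kl,DKP,AK}.

We are concerned with the case where undamped geodesics exist but lie in the support of $b$. L\'eautaud and Lerner \cite{LL} found the sharp rate $t^{-1-1/\gamma}$ when they fill a flat subtorus and $b$ is a function of the transverse variables, homogeneous of degree $2\gamma$. Burq and Zuily treated dampings comparable to the power $2\gamma$ of the distance to a submanifold. They obtained $t^{-1-1/\gamma}$ in product geometries \cite{BZ1}, and $t^{-1/\gamma}$, which is sharp on spheres, in general \cite{BZ2}. Kleinhenz \cite{Kl} allowed other profiles, as well as crossing undamped geodesics on the two-torus. Datchev, Kleinhenz and Prouff \cite{DKP} covered power-like dampings on the two-torus with finitely many glancing points, under bounds of the type $|\partial^\alpha b|\ls b^{1-|\alpha|/4}$.

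Each of these results prescribes the form of $b$ near the undamped set. They leave open which condition takes the place of geometric control for a general damping, even one as simple as a trigonometric polynomial. One cannot answer this by bounding $b$ from below by a model, since the decay rate has no general monotonicity with respect to $b$, see \cite[Sec.~2]{AL}.

We show that the answer is geometric control by the jets of $b$. Let $\ord_xb\in\{0,2,4,\dots,\infty\}$ be the order of vanishing of $b$ at $x$, and put
\begin{equation}\label{eq:m}
m=m(b):=\sup_{\gamma}\ \min_{s\in\R}\ \ord_{\gamma(s)}b ,
\end{equation}
where $\gamma$ runs over all complete unit speed geodesics. Thus $m=0$ is the classical condition, and $m<\infty$ for every real-analytic $b$. Suppose that $0<m<\infty$. On a flat torus of any dimension we prove (Theorem~\ref{thm:T}) that
\begin{equation}\label{eq:introT}
c\,t^{-1-\frac2m}\le\cE(t)\le C_\eps\,t^{-1-\frac2m+\eps},\qquad t\ge1,\quad\eps>0 .
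\end{equation}
On an arbitrary closed manifold we prove (Theorem~\ref{thm:M}) that
\begin{equation}\label{eq:introM}
\cE(t)\le C_\eps\,t^{-\frac2m+\eps},\qquad t\ge1,\quad\eps>0,
\end{equation}
while $\cE(t)\ge c\,t^{-2/m}$ on round spheres. For real-analytic data both upper bounds hold with $\eps=0$. In particular, on flat tori and spheres the exact decay rate of every analytic damping with $m>0$ is read off from \eqref{eq:m}. The lower bounds come from the quasimodes of \cite{LL,BZ2}. The upper bounds are, to our knowledge, new.

Our strategy is adapted from the work of Arnal and Siegl \cite{AS} on one-dimensional Schr\"odinger operators with complex potentials. They separate the region where the imaginary part of the potential is large from a window around a turning point. The window is rescaled so that the potential can be replaced by its Taylor polynomial, and the resolvent norm is obtained from the resulting Airy operator. Here the turning point becomes a possibly singular set, the windows travel along geodesics, and the model is a Schr\"odinger equation observed through a time-dependent polynomial. On the torus there are four steps.
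\begin{enumerate}[\upshape(1),wide]
\item A wave packet which reaches strong damping is controlled by what is observed there (Proposition~\ref{prop:away}). Recurrence of the linear flow shows that it cannot arrive abruptly.
\item Along the other packets, the rescaled damping at successive return times is almost a polynomial in time and space. An estimate for the model equation, which is insensitive to the zeros of that polynomial, controls these packets (Proposition~\ref{prop:near}).
\item A quasimode gives the lower bound (Proposition~\ref{prop:low}).
\item The first two estimates are combined by an induction on the size of the window (Proposition~\ref{prop:scales}).
\end{enumerate}
On a general manifold the model estimate is applied once, over a short time.

The model estimate (Proposition~\ref{prop:model}) is the main new tool. Its proof uses two classical facts: Gaussians are eigenfunctions of annihilation operators \cite{Ba}, and holomorphic functions can be divided by polynomials with bounds \cite{Ma}. The size function $Y$ below is in the spirit of the Fefferman--Phong theory \cite{Fe}. The Noetherian argument in Lemma~\ref{lem:poly} is Bautin's, see \cite{FY}.

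Section~\ref{sec:pre} collects the tools. Flat tori are treated in Section~\ref{sec:T} and general manifolds in Section~\ref{sec:M}. Extensions and limitations are discussed in Section~\ref{sec:ext} and examples are given in Section~\ref{sec:ex}. The model estimate is proved in Appendix~\ref{app}.

\section{Notation and preliminaries}\label{sec:pre}

We write $\|\cdot\|$ for $L^2$ norms, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $D=-i\nabla$. For a polynomial $q$, the symbol $\|q\|$ denotes the largest modulus of its coefficients. The relation $A\ls B$ means that $A\le CB$ with $C$ independent of the functions being estimated and of the parameters $\la,\delta,\ell,\Lambda,L$ introduced below. Throughout, $0<m<\infty$ and $\la$ is large.

\subsection{Resolvent bounds and decay rates}
Let
\[
H:=-\Delta-\la^2,\qquad P(\la):=H+i\la b .
\]
If $P(\la)u=f$, then the imaginary part of $\int f\bar u$ gives
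\begin{equation}\label{eq:diss}
\la\|b^{\frac12}u\|^2\le\|f\|\|u\| .
\end{equation}
Since $P(\la)$ is Fredholm of index zero, it is enough to prove a priori bounds for smooth $u$. By the Borichev--Tomilov theorem \cite{BT}, in the form \cite[Prop.~2.4]{AL}, for any $\alpha>0$
\begin{equation}\label{eq:BT}
\cE(t)=O(t^{-\alpha})\iff\|P(\la)^{-1}\|=O(\la^{\frac1\alpha-1}).
\end{equation}
If a smooth damping $a$ satisfies geometric control, then $\|(H+i\la a)^{-1}\|=O(\la^{-1})$, see \cite{RT} and \cite[Sec.~2]{AL}. Hence, if an open set $\Omega$ meets every geodesic,
\begin{equation}\label{eq:GCC}
\|u\|\ls\la^{-1}\|Hu\|+\|u\|_{L^2(\Omega)} .
\end{equation}

\begin{lemma}\label{lem:low}
Let $\la_j\uparrow\infty$ with $\la_{j+1}\ls\la_j$. If there are $u_j\ne0$ with $\|P(\la_j)u_j\|\ls\la_j^{1-1/\alpha}\|u_j\|$, then $\cE(t)\gs t^{-\alpha}$ for $t\ge1$.
\end{lemma}
\begin{proof}
Let $\psi$ be the solution with data $(u_j,i\la_ju_j)$. Their norm in $H^2\times H^1$ is $O(\la_j^2\|u_j\|)$. The energy inequality for $\psi-e^{i\la_jt}u_j$ gives
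\[
\|\partial_t\psi(t)\|\ge\la_j\|u_j\|-t\|P(\la_j)u_j\| .
\]
Take $\la_j$ comparable to a large multiple of $t^\alpha$.
\end{proof}

\subsection{Parameters and the size function}
In the rest of this section, $\X$ is a flat torus or $\R^d$, and $b\ge0$ is a smooth function on $\X$ with bounded derivatives. We put
\[
n:=2m+3,\qquad K:=n+d+2 .
\]
An integer $N\ge1$, depending only on $d$ and $m$, will be fixed later. A small parameter $\delta$ lets us treat two cases at once.
\begin{itemize}
\item[(S)] In the smooth case, $\delta=\la^{-\eps}$ with a fixed small $\eps\in(0,1/N]$.
\item[(A)] In the analytic case, $\delta$ is a small number independent of $\la$, and $\la\ge\delta^{-N}$.
\end{itemize}
The constants in $\ls$ may depend on $N$ and $\eps$. In both cases $\delta$ may be taken as small as these constants require. We write $A\preceq B$ if $A\ls\delta^{-\nu}B$ for some $\nu$ which depends \emph{only on $d$ and $m$}.

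We shall choose a length $\ell_0$ such that $\mu:=\ell_0^{-m-2}$ lies in $[\la,\la^{m+2}]$. For $0<\ell\le\ell_0$ define
\[
W:=1+\mu b,\qquad Y(x)=Y_\ell(x):=\sum_{|\alpha|\le n}\ell^{2+|\alpha|}|\partial^\alpha W(x)| .
\]
Then $Y\ge\ell^2W\ge\ell^2$ and
\begin{equation}\label{eq:rem}
\mu\ell^{n+1}\le\mu^{-1}\le\delta^N .
\end{equation}
Taylor's formula therefore yields
\begin{equation}\label{eq:temp}
Y(x+\ell y)\ls\langle y\rangle^{n+1}Y(x),\qquad y\in\R^d .
\end{equation}

\subsection{Localisation in phase space}
For integers $r\ge0$ we use the norms
\[
\|\chi\|_r:=\|\langle D\rangle^r\langle y\rangle^r\chi\|,\qquad\|w\|_{-r}:=\|\langle D\rangle^{-r}\langle y\rangle^{-r}w\|
\]
on $\R^d$. They are dual with respect to the bilinear pairing $(w,\chi)=\int w\chi$, and the first is equivalent to $\sum_{|\alpha|,|\beta|\le r}\|y^\alpha\partial^\beta\chi\|$. For a real positive definite matrix $G$, let
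\[
\Delta_G:=\sum G_{ij}\partial_i\partial_j,\qquad\varphi_G(y):=e^{-\frac12y\cdot G^{-1}y}.
\]
All such matrices will stay in a fixed compact set.

The view of a function $u$ on $\X$ from the point $z=(x,\xi)\in\X\times\R^d$ is
\[
u_z(y):=\ell^{\frac d2}e^{-i\ell\xi\cdot y}u(x+\ell y),\qquad y\in\R^d .
\]
We set
\[
Tu(z):=(u_z,\varphi_G),\qquad\cN u(z):=\|u_z\|_{-K},
\]
where $G$ may depend on $x$. Plancherel's theorem gives, with $c_K>0$,
\begin{equation}\label{eq:Pl}
\begin{aligned}
\int|Tu(x,\xi)|^2d\xi&=(2\pi)^d\int\varphi_G(y)^2|u(x+\ell y)|^2dy,\\
\int\cN u(x,\xi)^2d\xi&=c_K\int\langle y\rangle^{-2K}|u(x+\ell y)|^2dy .
\end{aligned}
\end{equation}
Suppose that a weight $\rho>0$ on $\X$ satisfies $\rho(x+\ell y)\ls\langle y\rangle^{n+1}\rho(x)$. Since $2K>2n+2+d$, integration of \eqref{eq:Pl} in $x$ shows that
\begin{equation}\label{eq:wt}
\|\rho\,\cN u\|\ls\|\rho u\|\ls\|\rho\,Tu\| .
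\end{equation}
The outer norms are taken over $\X\times\R^d$. By \eqref{eq:temp}, this applies to $\rho=1$, $Y^{-1}$, $(1+Y)^{-1/2}$ and, uniformly in $\Lambda>0$, to
\[
\rho_\Lambda:=\min\{1,Y/\Lambda\}.
\]

\subsection{Polynomial approximation along rays}
Let $X$ be a fixed smooth vector field on $\X\times S^{d-1}$ or on $\X\times\R^d$, and let $\mathcal K$ be a compact subset of that space. In case (A) we assume that $X$ and $b$ are analytic near $\mathcal K$. For $\zeta\in\mathcal K$ and $0\le\tau\le\delta$, let $x(s)\in\X$ be the base point of $\exp(s\tau X)\zeta$.

Given $k$, we denote by $\pi_\alpha(s)$ the Taylor polynomial of degree $k$ of $s\mapsto\partial^\alpha W(x(s))$ at $0$. We put $J:=k+n$ and
\begin{equation}\label{eq:q}
q(s,y):=\sum_{|\alpha|\le n}\ell^{2+|\alpha|}\pi_\alpha(s)\frac{y^\alpha}{\alpha!},\qquad V_j(y):=\ell^2W(x(j)+\ell y).
\end{equation}

\begin{lemma}\label{lem:poly}
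There is $k$, independent of $\la,\delta,\ell,\zeta,\tau$, such that for $j=0,\dots,J$ and each multi-index $\beta$
\begin{gather}
|\partial_y^\beta(V_j(y)-q(j,y))|\ls\delta^N\|q\|\langle y\rangle^{n+1},\label{eq:app}\\
Y(x(j))\ls\|q\|\ls\max_{1\le j'\le k+1}Y(x(j')).\label{eq:size}
\end{gather}
\end{lemma}
\begin{proof}
Let $F=\partial^\alpha b$ with $|\alpha|\le n$, regarded as a function on phase space. The Taylor polynomial of $F(x(s))$ is
\[
\pi(s)=\sum_{j\le k}\frac{(\tau s)^j}{j!}X^jF(\zeta).
\]
In case (S) choose $k\ge N+(m+2)/\eps$. Then $\mu|F(x(s))-\pi(s)|\ls\mu\delta^{k+1}\le\delta^N$ for $0\le s\le J$.

In case (A) we use that the ring of analytic germs at a point is Noetherian. Near each point there is thus a relation $X^{k_0+1}F=\sum_{j\le k_0}a_jX^jF$ with analytic $a_j$, to which $X$ can be applied repeatedly. By compactness there is one $k_0$ such that, near $\mathcal K$ and for each fixed $r$,
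\[
|X^rF|\ls\sum_{j\le k_0}|X^jF| .
\]
By Gronwall's lemma, the sum on the right grows at most by a bounded factor along our curve. Choosing $k=k_0+N$, we obtain
\[
|F(x(s))-\pi(s)|\ls\tau^{k+1}\sum_{j\le k_0}|X^jF(\zeta)|\ls\delta^N\|\pi\|,\qquad0\le s\le J .
\]

Let $t_j$ be the Taylor polynomial of degree $n$ of $V_j$ at $0$. Its norm is comparable to $Y(x(j))$. We have $\|q\|\ge q(0,0)\ge\ell^2$, so in both cases
\begin{equation}\label{eq:tj}
\|t_j-q(j,\cdot)\|\ls\delta^N\|q\| .
\end{equation}
Each derivative of $V_j-t_j$ is $O(\mu\ell^{n+3}\langle y\rangle^{n+1})$. Together with \eqref{eq:rem} this proves \eqref{eq:app}. Finally, $\|q\|$ is comparable to $\max_{1\le j\le k+1}\|q(j,\cdot)\|$, so \eqref{eq:size} follows from \eqref{eq:tj} for small $\delta$.
\end{proof}

\subsection{The model equation}
Let $w\in C^1([0,S];\mathcal S'(\R^d))$, $S\ge1$, solve
\begin{equation}\label{eq:model}
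\partial_sw-i\Delta_Gw=F .
\end{equation}
We have $e^{is\Delta_G}y\,e^{-is\Delta_G}=y+2isG\nabla$, and hence $\|e^{is\Delta_G}\chi\|_r\ls\langle s\rangle^r\|\chi\|_{2r}$. By Duhamel's formula, for $s,s'\in[0,S]$,
\begin{equation}\label{eq:Duh}
|(w(s'),\chi)|\ls S^r\|\chi\|_{2r}\Big(\|w(s)\|_{-r}+\Big|\int_s^{s'}\|F\|_{-r}\Big|\Big).
\end{equation}
The next result recovers a Gaussian coefficient of $w(0)$ from finitely many products of $w$ with approximately polynomial functions, wherever the zeros of the latter may be.

\begin{proposition}\label{prop:model}
Fix $r,k,n$ and let $J=k+n$. Let $q(s,y)$ be a polynomial of degree at most $k$ in $s$ and at most $n$ in $y$, and let $\sigma\ge1$, $0\le\eta\le1$. Let $V_0,\dots,V_J$ be smooth functions with polynomially bounded derivatives and
\[
|\partial^\beta(V_j-q(j,\cdot))|\le\eta\|q\|\langle y\rangle^{n+1},\qquad|\beta|\le2r .
\]
If $w$ solves \eqref{eq:model} on $[0,J\sigma]$, then for every $j_0\in\{0,\dots,J\}$
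\begin{equation}\label{eq:modelest}
\begin{aligned}
\|q(\cdot/\sigma,\cdot)\|\,|(w(0),\varphi_G)|\le C\sigma^{3r+n+1}\Big(&\sum_{j=0}^J\|V_jw(j\sigma)\|_{-r}+\eta\|q\|\|w(j_0\sigma)\|_{-r}\\
&+\|q\|\int_0^{J\sigma}\|F\|_{-r}\,ds\Big).
\end{aligned}
\end{equation}
The constant $C$ depends only on $r,k,n,d$ and on the compact set containing $G$.
\end{proposition}

\section{The norm of the resolvent on flat tori}\label{sec:T}

\subsection{Assumptions and statement of the result}

\begin{assumption}\label{asm}
The damping $b\in C^\infty(M)$ is non-negative, and the number $m$ in \eqref{eq:m} satisfies $0<m<\infty$.
\end{assumption}

\begin{theorem}\label{thm:T}
Let $M=\T=\R^d/\Gamma$ be a flat torus and let Assumption~\ref{asm} hold. Then, for every $\eps>0$,
\begin{equation}\label{eq:resT}
\|P(\la)^{-1}\|=O\big(\la^{-\frac2{m+2}+\eps}\big),\qquad\la\to+\infty,
\end{equation}
and \eqref{eq:introT} holds. If $b$ is real-analytic, both statements hold with $\eps=0$.
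\end{theorem}

\subsubsection{Remarks on the assumptions}\label{sss:rem}
The set $\{x:\ord_xb\le m\}$ is open and meets every geodesic. The unit cotangent bundle is compact, so this set has a relatively compact open subset $\Omega$ which meets every geodesic segment of some fixed length $T_0$. On the torus there is therefore $c_0\in(0,1]$ such that
\begin{equation}\label{eq:jets}
\sum_{|\alpha|\le m}|\partial^\alpha b|\ge c_0\quad\text{on }\Omega .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:T}}
We take $G=I$ and $\ell_0:=\la^{-1/(m+2)}$, so that $\mu=\la$. Let $P(\la)u=f$ and put
\[
\cQ:=\int_\T W|u|^2+\ell_0^2\|f\|^2 .
\]
For $0<\ell\le\ell_0$ we collect the source terms in the function
\[
\cG:=\ell^2(1+Y)^{-\frac12}\big(\cN(Wu)+\cN(Hu)\big).
\]
Since $|Hu|\le|f|+W|u|$ and $\ell^2W\le Y$, it follows from \eqref{eq:wt} that
\begin{equation}\label{eq:G}
\|\cG\|^2\ls\ell^2\cQ .
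\end{equation}

For $z=(x,\xi)$ let $x_s:=x+2s\ell^2\xi$ and $\Phi_sz:=(x_s,\xi)$. With $\vartheta(s):=-s\ell^2(|\xi|^2+\la^2)$, direct differentiation shows that
\begin{equation}\label{eq:w}
w(s):=e^{i\vartheta(s)}u_{\Phi_sz}\quad\text{solves \eqref{eq:model} with}\quad F(s)=i\ell^2e^{i\vartheta(s)}(Hu)_{\Phi_sz}.
\end{equation}
In particular $\|F(s)\|_{-K}\le(1+Y(x_s))^{1/2}\cG(\Phi_sz)$. For $h\ge0$ define
\[
\cM h(z):=h(z)+\sup_{s>0}\frac1s\int_0^sh(\Phi_{s'}z)\,ds' .
\]
The flow $\Phi$ preserves the measure, so $\|\cM h\|\le C\|h\|$ with an absolute constant by Wiener's dominated ergodic theorem \cite{Wi}.

The set of return times
\[
B:=\{\sigma\ge0:\ \dist(2\sigma\ell^2\xi,\Gamma)\le\delta\}
\]
satisfies, with $c_1>0$ depending only on $\Gamma$,
\begin{equation}\label{eq:Bohr}
|B\cap[0,s]|\ge c_1\delta^ds,\qquad s>0 .
\end{equation}
This is Dirichlet's pigeonhole argument. Cover $\T$ by at most $c_1^{-1}\delta^{-d}$ closed sets of diameter at most $\delta$. One of them is visited by $2\sigma\ell^2\xi$ for a closed set $B'\subset[0,s]$ of times $\sigma$ with $|B'|\ge c_1\delta^ds$, and $B'-\min B'\subset B$.

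If $\sigma\in B$, there is $a\in\R^d$ with $|a|\le\delta$ such that $x_{s+j\sigma}=x_s+ja$ in $\T$ for all integers $j$. We apply Lemma~\ref{lem:poly} to such progressions, with $X=\omega\cdot\nabla_x$ on $\T\times S^{d-1}$ and $\tau=|a|$. This fixes $k$ and $J$. Finally, let
\[
R:=2c_1^{-1}\delta^{-d},\qquad S:=JR,\qquad Y^*(z):=\max_{0\le s\le S}Y(x_s).
\]
Note that $S\preceq1$ and $|B\cap[1,R]|\ge1$.

\subsubsection{Step 1: estimate on rays which reach strong damping}

\begin{proposition}\label{prop:away}
If $Y^*(z)\ge\Lambda>0$, then
\[
|Tu(z)|\preceq\cM(\rho_\Lambda\cN u)(z)+(1+\Lambda)^{\frac12}\cM\cG(z).
\]
\end{proposition}
\begin{proof}
If $Y(x)\ge\Lambda$, then $\rho_\Lambda(x)=1$ and there is nothing to prove. Otherwise let $s_1\in(0,S]$ be the first time at which $Y(x_{s_1})=\Lambda$.

For $\sigma\in B\cap[0,s_1/(k+1)]$, apply \eqref{eq:size} to the progression $x_{s_1-j\sigma}$. It shows that $Y(x_{s_1-j\sigma})\ge c\Lambda$ for some $j\in\{1,\dots,k+1\}$, with a constant $c>0$. Let
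\[
E:=\{s\in[0,s_1]:\ Y(x_s)\ge c\Lambda\}.
\]
Then $|B\cap[0,s_1/(k+1)]|\le(k+1)|E|$, so $|E|\gs\delta^ds_1$ by \eqref{eq:Bohr}.

We have $Y(x_s)\le\Lambda$ on $[0,s_1]$ and $\rho_\Lambda(x_s)\gs1$ on $E$. By \eqref{eq:Duh} and \eqref{eq:w}, for every $s\in E$,
\[
|Tu(z)|\ls S^K\Big((\rho_\Lambda\cN u)(\Phi_sz)+(1+\Lambda)^{\frac12}\int_0^{s_1}\cG(\Phi_{s'}z)\,ds'\Big).
\]
Averaging over $s\in E$ proves the claim.
\end{proof}

\subsubsection{Step 2: estimate near the zero set}

\begin{proposition}\label{prop:near}
If $Y^*(z)\le L$ with $L\ge1$, then
\[
Y(x)|Tu(z)|\preceq L^{\frac32}\cM\cG(z)+\delta^NL\,\cM(\rho_1\cN u)(z).
\]
\end{proposition}
\begin{proof}
Let $\sigma\in B\cap[1,R]$, and let $q$ and $V_j$ be given by \eqref{eq:q} for the progression $x_{j\sigma}=x+ja$. Then
\[
\|q(\cdot/\sigma,\cdot)\|\ge\|q(0,\cdot)\|\gs Y(x)
\]
and
\[
\|V_jw(j\sigma)\|_{-K}=\ell^2\cN(Wu)(\Phi_{j\sigma}z)\ls L^{\frac12}\cG(\Phi_{j\sigma}z).
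\]
Choose $j_0\le J$ which maximises $Y(x_{j_0\sigma})$. By \eqref{eq:size},
\[
\|q\|\ls Y(x_{j_0\sigma})\le L\rho_1(x_{j_0\sigma})\le L .
\]
In view of \eqref{eq:app}, Proposition~\ref{prop:model} applies with $r=K$ and $\eta=C\delta^N$. The power of $\sigma$ in \eqref{eq:modelest} does not depend on $k$, so
\[
Y(x)|Tu(z)|\preceq\sum_{j=0}^J\Big(L^{\frac12}\cG+\delta^NL\rho_1\cN u\Big)(\Phi_{j\sigma}z)+L^{\frac32}\int_0^S\cG(\Phi_sz)\,ds .
\]
Now integrate over $\sigma\in B\cap[1,R]$. This set has measure at least $1$, and $\int_1^Rh(\Phi_{j\sigma}z)\,d\sigma\le R\,\cM h(z)$ for every $j\ge0$.
\end{proof}

\subsubsection{Step 3: lower estimate}

\begin{proposition}\label{prop:low}
If $b$ vanishes to order at least $j\ge1$ at every point of some geodesic of $\T$, then $\cE(t)\gs t^{-1-2/j}$ for $t\ge1$.
\end{proposition}
\begin{proof}
The closure of the geodesic is a translate of a subtorus, on which $b$ still vanishes to order at least $j$. It contains a closed geodesic, of length $l$ say. A neighbourhood of the latter is isometric to the product of $\R/l\mathbb Z$ and a ball. In the corresponding coordinates $(x_1,x')$ we have $b\ls|x'|^j$.

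As in \cite{LL}, take $0\ne\chi\in C_c^\infty(\R^{d-1})$, $\la\in(2\pi/l)\mathbb N$ and
\[
u=e^{i\la x_1}\chi\big(\la^{\frac1{j+2}}x'\big).
\]
Then $\|P(\la)u\|\ls\la^{2/(j+2)}\|u\|$, and Lemma~\ref{lem:low} applies.
\end{proof}

\subsubsection{Step 4: combining the estimates}
The mass of $u$ in the region where the damping is visible at scale $\ell$ is
\[
I(\ell):=\int_\T\min\{1,Y_\ell\}^2|u|^2 .
\]

\begin{proposition}\label{prop:scales}
There is $N$, depending only on $d$ and $m$, such that $I(\ell)\preceq\ell^2\cQ$ for all $0<\ell\le\ell_0$.
\end{proposition}
\begin{proof}
Let $L\ge1$. We use Proposition~\ref{prop:near} where $Y^*\le L$, and Proposition~\ref{prop:away} with $\Lambda=L$ elsewhere. Since $\rho_1\le Y$ and $\rho_1\le1$, we obtain on all of phase space
\[
\rho_1|Tu|\preceq L^{\frac32}\cM\cG+\delta^NL\,\cM(\rho_1\cN u)+\cM(\rho_L\cN u).
\]
Put $\ell':=\ell L^{-1/(n+2)}$. Then $Y_\ell/L\le Y_{\ell'}$, and so $\|\rho_Lu\|^2\le I(\ell')$. Taking norms and using \eqref{eq:wt} and \eqref{eq:G}, we find
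\[
I(\ell)\le C\delta^{-\nu}\Big(L^3\ell^2\cQ+\delta^{2N}L^2I(\ell)+I(\ell')\Big).
\]
Here $\nu$ depends only on $d$ and $m$, and $C$ is independent of $\delta$, $L$ and $\ell$.

We can therefore choose
\[
L:=\delta^{-(\nu+1)(n+2)/2},\qquad2N\ge(\nu+1)(n+3).
\]
Then $(\ell'/\ell)^2=\delta^{\nu+1}$ and $\delta^{2N}L^2\le\delta^{\nu+1}$. Once $C\delta\le1/3$, it follows that
\[
\frac{I(\ell)}{\ell^2}\le2C\delta^{-\nu}L^3\cQ+\frac12\,\frac{I(\ell')}{\ell'^2}.
\]
As $\ell\to0$ we have $\ell^{-2}I(\ell)\ls\la^2\ell^2\|u\|^2\to0$. Iteration thus gives $I(\ell)\le4C\delta^{-\nu}L^3\ell^2\cQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
Let $\ell=\ell_0$. If $|\xi|\ge\la/2$, the segment $\{x_s:0\le s\le1\}$ has length at least $\la^{m/(m+2)}\ge T_0$. It therefore meets $\Omega$, where $Y\ge c_0\la\ell_0^{m+2}=c_0$ by \eqref{eq:jets}. Proposition~\ref{prop:away} with $\Lambda=c_0$, followed by \eqref{eq:wt}, \eqref{eq:G} and Proposition~\ref{prop:scales}, gives
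\[
\int_{|\xi|\ge\la/2}|Tu|^2\,dx\,d\xi\preceq I(\ell_0)+\ell_0^2\cQ\preceq\ell_0^2\cQ .
\]

For the remaining frequencies, write $u=\sum_\kappa\hat u_\kappa e^{i\kappa\cdot x}$. Then
\[
Tu(x,\xi)=(2\pi\ell_0)^{\frac d2}\sum_\kappa\hat u_\kappa e^{i\kappa\cdot x}e^{-\ell_0^2|\kappa-\xi|^2/2}.
\]
We have $\la\ell_0\to\infty$, and $||\kappa|^2-\la^2|\gs\la^2$ for $|\kappa|\le3\la/4$. Hence
\[
\int_{|\xi|\le\la/2}|Tu|^2\,dx\,d\xi\ls\la^{-4}\|Hu\|^2+o(1)\|u\|^2\ls\la^{-4}\|f\|^2+o(1)\|u\|^2 .
\]

Adding the two bounds and using \eqref{eq:wt} and \eqref{eq:diss}, we arrive at
\[
\|u\|^2\le C\delta^{-\nu}\ell_0^2\big(\|u\|^2+\|f\|\|u\|+\ell_0^2\|f\|^2\big),
\]
with a new $\nu$ depending only on $d$ and $m$. The factor $\delta^{-\nu}\ell_0^2$ tends to $0$ in case (A), and also in case (S) if $\eps$ is small. Consequently $\|u\|\ls\delta^{-\nu}\ell_0^2\|f\|$. This is \eqref{eq:resT}, without loss in case (A).

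The upper bound for $\cE$ follows from \eqref{eq:BT}. The supremum in \eqref{eq:m} is attained, so the lower bound is Proposition~\ref{prop:low} with $j=m$.
\end{proof}

\section{The norm of the resolvent on general manifolds}\label{sec:M}

\subsection{Statement of the result}

\begin{theorem}\label{thm:M}
Let $M$ be a closed connected Riemannian manifold and let Assumption~\ref{asm} hold. Then, for every $\eps>0$,
\begin{equation}\label{eq:resM}
\|P(\la)^{-1}\|=O\big(\la^{\frac m2-1+\eps}\big),\qquad\la\to+\infty,
\end{equation}
and \eqref{eq:introM} holds. If $M$, its metric and $b$ are real-analytic, both statements hold with $\eps=0$. If $M$ is a round sphere, then $\cE(t)\gs t^{-2/m}$ for $t\ge1$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:M}}
Recurrence is no longer available, and we follow each packet only over a distance of order $\delta$. We take
\[
N=1,\qquad\ell=\ell_0:=(\delta/\la)^{\frac12},\qquad\mu=\ell^{-m-2}.
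\]
Note that $\la^{-1}\le\ell\le\delta$.

\subsubsection{Step 1: estimate near a point of finite order}

\begin{proposition}\label{prop:loc}
Every point where $\ord b\le m$ has a neighbourhood $\omega$ with the following property. For each $A\ge1$, if $\delta$ is small and $\la$ is large,
\[
\|u\|_{L^2(\omega)}^2\le\big(C_0A^{-2}+C_A\delta^2\big)\|u\|^2+C_A\big(\ell^{-m}\|b^{\frac12}u\|^2+\la^{-2}\|Hu\|^2\big).
\]
The constants $C_0$ and $C_A$ are independent of $\la,\delta,u$, and $C_0$ is independent of $A$.
\end{proposition}
\begin{proof}
We work in a chart, analytic in case (A). Choose balls $\omega\Subset\omega_1\Subset\omega_2$ around the point, with $\sum_{|\alpha|\le m}|\partial^\alpha b|\gs1$ on $\omega_2$. Then $Y\gs\mu\ell^{m+2}=1$ on $\omega_2$. Write
\[
-\Delta=\sum g^{ij}D_iD_j+\sum h^jD_j,\qquad p(x,\xi):=\sum g^{ij}(x)\xi_i\xi_j .
\]
We extend $b$ and these coefficients from $\omega_2$ to $\R^d$ with bounded derivatives, keeping $b\ge0$ and uniform ellipticity.

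Let $v:=\chi u$, where $\chi\in C_c^\infty(\omega_2)$ equals $1$ on $\omega_1$. Since $\|\nabla u\|\ls\la\|u\|+\la^{-1}\|Hu\|$, we have
\begin{equation}\label{eq:v}
\|\nabla v\|\ls\la\|u\|+\la^{-1}\|Hu\|,\qquad\|Hv\|\ls\la\|u\|+\|Hu\| .
\end{equation}
We define $Tv(x,\xi)$ with $G=(g^{ij}(x))$. By \eqref{eq:Pl},
\begin{equation}\label{eq:v1}
\|u\|_{L^2(\omega)}^2\ls\int_{\omega_1\times\R^d}|Tv|^2 .
\end{equation}
Plancherel's theorem also gives $\int|\xi|^2|Tv|^2\ls\|\nabla v\|^2+\ell^{-2}\|v\|^2$. Hence
\begin{equation}\label{eq:v2}
\int_{|\xi|\ge A\la}|Tv|^2\ls A^{-2}\big(\|u\|^2+\la^{-4}\|Hu\|^2\big).
\end{equation}
The constants so far are independent of $A$. From now on they may depend on it.

Let $z=(x,\xi)$ belong to $Z:=\omega_1\times\{|\xi|\le A\la\}$, and let $\Phi_sz=(x_s,\xi_s)$ be the Hamiltonian flow of $p$ at time $\ell^2s$. By homogeneity, $(x_s,\xi_s/\la)$ is the trajectory of $(x,\xi/\la)$ at time $\delta s$. Thus Lemma~\ref{lem:poly} applies to the curve $x_s$, with $X$ the Hamilton field of $p$, $\tau=\delta$ and $\mathcal K=\overline{\omega_1}\times\{|\xi|\le A\}$. For $0\le s\le J$ we have $|x_s-x|\ls\delta$ and $|\xi_s|\ls\la$.

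Put $w(s):=e^{i\vartheta(s)}v_{\Phi_sz}$ with $\vartheta(s):=-s\ell^2(p(z)+\la^2)$. Passing from $v$ to $v_{\Phi_sz}$ turns the position into $x_s+\ell y$ and $D$ into $\xi_s+\ell^{-1}D_y$. Hamilton's equations give $\partial_sw=i\mathcal L_sw$, where
\[
\mathcal L_s:=\ell^2(p-\la^2)+\ell^3\partial_xp\cdot y+\ell\,\partial_\xi p\cdot D_y
\]
and $p$ and its derivatives are evaluated at $\Phi_sz$. On the other hand, Taylor expansion of the coefficients gives
\[
\ell^2e^{i\vartheta}(Hv)_{\Phi_sz}=(\mathcal L_s-\Delta_G+\mathcal R_s)w .
\]
The operator $\mathcal R_s$ is the sum over $i,j$ of the terms
\begin{align*}
&\ell^2\xi_{s,i}\xi_{s,j}\big(g^{ij}(x_s+\ell y)-g^{ij}(x_s)-\ell y\cdot\nabla g^{ij}(x_s)\big),\\
&2\ell\xi_{s,i}\big(g^{ij}(x_s+\ell y)-g^{ij}(x_s)\big)D_j,\qquad\big(g^{ij}(x_s+\ell y)-g^{ij}(x)\big)D_iD_j,
\end{align*}
and of $\sum_j\ell^2h^j(x_s+\ell y)(\xi_{s,j}+\ell^{-1}D_j)$. Since $\ell^2\la=\delta$ and $\ell\le\delta$, its coefficients and all their derivatives are $O(\delta\langle y\rangle^2)$. Therefore $w$ solves \eqref{eq:model} with
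\[
\|F(s)\|_{-K-2}\ls\big(\delta\,\cN v+\ell^2\cN(Hv)\big)(\Phi_sz).
\]

We apply Proposition~\ref{prop:model} with $r=K+2$, $\sigma=1$, $j_0=0$ and $\eta=C\delta$. We then divide by $\|q\|$, which dominates each $Y(x_j)$ by \eqref{eq:size}. The result is
\begin{align*}
|Tv(z)|\ls{}&\sum_{j=0}^J\big(\ell^2Y^{-1}\cN(Wv)\big)(\Phi_jz)+\delta\,\cN v(z)\\
&+\int_0^J\big(\delta\,\cN v+\ell^2\cN(Hv)\big)(\Phi_sz)\,ds .
\end{align*}
The flow preserves $dx\,d\xi$. Moreover $\ell^2W\le Y$, and $Y\gs1$ on the support of $v$. It follows from \eqref{eq:wt} that
\[
\int_Z|Tv|^2\ls\ell^2\int W|v|^2+\delta^2\|v\|^2+\ell^4\|Hv\|^2 .
\]
Here $\ell^2W\le\delta^2+\ell^{-m}b$. Together with \eqref{eq:v}--\eqref{eq:v2}, this proves the claim.
\end{proof}

\subsubsection{Step 2: lower estimate on spheres}

\begin{proposition}\label{prop:sph}
If $b$ vanishes to order at least $j\ge1$ at every point of a great circle of the unit sphere $S^d\subset\R^{d+1}$, then $\cE(t)\gs t^{-2/j}$ for $t\ge1$.
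\end{proposition}
\begin{proof}
Let the circle be $\{x'=0\}$, where $x=(x_1,x_2,x')$, so that $b\ls|x'|^j$. As in \cite{BZ2}, take $u=(x_1+ix_2)^l$. Then $Hu=0$ for $\la^2=l(l+d-1)$, and $|u|^2=(1-|x'|^2)^l$. Hence $\|P(\la)u\|\ls\la^{1-j/2}\|u\|$, and Lemma~\ref{lem:low} applies.
\end{proof}

\subsubsection{Step 3: combining the estimates}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Cover the closure of the set $\Omega$ from Sub-section~\ref{sss:rem} by finitely many of the neighbourhoods in Proposition~\ref{prop:loc}, and use \eqref{eq:GCC}. Taking first $A$ large and then $\delta$ small, we can absorb the terms containing $\|u\|^2$. This gives
\[
\|u\|^2\ls\ell^{-m}\|b^{\frac12}u\|^2+\la^{-2}\|Hu\|^2 .
\]
If $P(\la)u=f$, then $\la^{-2}\|Hu\|^2\ls\la^{-2}\|f\|^2+\|b^{1/2}u\|^2$. By \eqref{eq:diss} we conclude that
\[
\|u\|\ls\la^{-1}\ell^{-m}\|f\|=\delta^{-\frac m2}\la^{\frac m2-1}\|f\| .
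\]
This is \eqref{eq:resM}, without loss in case (A). The bounds for $\cE$ follow from \eqref{eq:BT} and Proposition~\ref{prop:sph}.
\end{proof}

\section{Extensions and further remarks}\label{sec:ext}

\subsection{Necessity of finite order}
If $m(b)=\infty$, Propositions~\ref{prop:low} and \ref{prop:sph} apply with every $j$. Thus, for smooth $b$, the condition $m(b)<\infty$ is necessary and sufficient for $\cE(t)=O(t^{-\alpha})$ to hold with some $\alpha>1$ on a flat torus, and with some $\alpha>0$ on a round sphere.

\subsection{Comparable dampings}
The equation $P(\la)u=f$ entered the upper bounds only through \eqref{eq:diss} and the inequality $|Hu|\le|f|+\la b|u|$. The lower bounds used only the size of $b$. Both theorems therefore extend to measurable dampings $\tilde b$ with $C^{-1}b\le\tilde b\le Cb$.

\subsection{Schr\"odinger operators with imaginary potentials}
Propositions~\ref{prop:away}, \ref{prop:near} and \ref{prop:scales} remain valid if the term $\la^2$ in $H$ is replaced by any real number, since it affects only the phase $\vartheta$. Suppose that $\ord_xb\le m$ at every point of $\T$. Then $I(\ell_0)\gs\|u\|^2$, and therefore
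\[
\sup_{E\in\R}\|(-\Delta+i\la b-E)^{-1}\|=O\big(\la^{-\frac2{m+2}+\eps}\big),
\]
with $\eps=0$ for analytic $b$. By separation of variables, the upper bound in \eqref{eq:introT} then also holds for the damping $b(x)$ on the product of $\T$ with any closed connected manifold.

\subsection{What is not proved}
We have not removed the loss of $\eps$ for general smooth $b$. It arises from taking $\delta=\la^{-\eps}$ in Lemma~\ref{lem:poly}. On manifolds other than spheres, $2/m$ is a guaranteed exponent which need not be the actual one, as the torus shows. Finally, the results of \cite{LL,BZ1,BZ2,Kl,DKP} also cover non-smooth profiles, such as non-integer powers, which are outside our setting.

\section{Examples}\label{sec:ex}

The tori in this section are $\T^d=\R^d/(2\pi\mathbb Z)^d$.

\subsection{A singular zero set}
On $\T^3$ let $b=h^2$ with $h=\sin^2x_1-\sin^3x_2$. The functions $\partial_1h$ and $\partial_1^2h$ have no common zero, so $\ord b\le4$ everywhere. Equality holds along the geodesic $x_1=x_2=0$. Hence $m=4$ and $\cE(t)$ is comparable to $t^{-3/2}$. The zero set has a cusp along this geodesic, and $b$ is not comparable to any power of the distance to it.

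\subsection{An order which varies along the geodesic}
On $\T^2$ let
\[
b=\sin^4x_1+\beta(x_2)\sin^2x_1,\qquad0\le\beta\in C^\infty .
\]
The undamped geodesics are $x_1=0$ and $x_1=\pi$. If $\beta\equiv0$, then $m=4$ and the exponent is $3/2$. For every other $\beta$, however small its support, $m=2$ and the exponent is $2$.

\subsection{The effect of curvature}
On $S^3\subset\R^4$ let $b=(x_3^2-x_4^3)^2$. This function vanishes to order $4$ on the great circle $x_3=x_4=0$, and to order $2$ at its other zeros. The singularity is the same as in the first example, but now $\cE(t)$ is comparable to $t^{-1/2}$.

\appendix
\section{The model equation}\label{app}

\subsection{Division by a polynomial}

\begin{lemma}\label{lem:div}
Let $\mathcal B$ be a closed ball in $\mathbb C^{d+1}$ with centre $o$, let $\Theta$ be holomorphic near $\mathcal B$, and let $Q$ be a polynomial of degree at most $J$. Then
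\[
|\Theta(o)|\max_{\mathcal B}|Q|\le2^J\max_{\mathcal B}|Q\Theta| .
\]
\end{lemma}
\begin{proof}
Restrict both functions to a complex line through $o$ and a point where $|Q|$ is maximal. This reduces the claim to the unit disc, with $o=0$ and $Q(t)=c\prod_j(t-t_j)$.

Replace each factor with $|t_j|<1$ by $1-\bar t_jt$. The new polynomial $\tilde Q$ has the same modulus as $Q$ on the unit circle. There, each of its factors is bounded by twice its modulus at $0$. Hence $\max|Q|\le2^J|\tilde Q(0)|$, and the claim follows from the maximum principle for $\tilde Q\Theta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}
Let $\mathcal B$ be the ball of radius $1/2$ about $(1,0)\in\mathbb C\times\mathbb C^d$. For $(\kappa,\zeta)$ near $\mathcal B$ put
\[
\varphi(y):=\exp\Big(-\frac{(y-\zeta)\cdot G^{-1}(y-\zeta)}{2\kappa}\Big),\qquad\Theta(\kappa,\zeta):=(w(0),\varphi).
\]
As $(\kappa,\zeta)$ runs over $\mathcal B$, the functions $\varphi$ form a bounded set in $\mathcal S(\R^d)$. The function $\Theta$ is holomorphic, $\Theta(1,0)=(w(0),\varphi_G)$, and
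\begin{equation}\label{eq:ann}
(y+\kappa G\nabla)\varphi=\zeta\varphi .
\end{equation}

The components of $y+cG\nabla$ commute for every $c\in\mathbb C$. We can therefore define
\[
\chi(s):=q(s,\,y+2is\sigma G\nabla)\,\varphi,\qquad s\in\mathbb C .
\]
This is a polynomial in $s$ of degree at most $J$ with values in $\mathcal S(\R^d)$. We evaluate it in two ways. At $s_*:=\kappa/(2i\sigma)$, equation \eqref{eq:ann} gives
\[
\chi(s_*)=Q(\kappa,\zeta)\varphi,\qquad Q(\kappa,\zeta):=q\big(\kappa/(2i\sigma),\zeta\big).
\]
At the integers $j=0,\dots,J$ we have
\[
\chi(j)=e^{ij\sigma\Delta_G}\big(q(j,\cdot)\varphi_j\big),\qquad\varphi_j:=e^{-ij\sigma\Delta_G}\varphi .
\]
Since $|s_*|\le1$, Lagrange interpolation expresses $\chi(s_*)$ through the $\chi(j)$ with bounded coefficients. Thus
\begin{equation}\label{eq:Lag}
|Q\Theta|\ls\sum_{j=0}^J|(w(0),\chi(j))|\quad\text{on }\mathcal B .
\end{equation}

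Write $q(j,\cdot)=V_j-e_j$. By Duhamel's formula,
\begin{align*}
(w(0),\chi(j))={}&(V_jw(j\sigma),\varphi_j)-(w(j\sigma),e_j\varphi_j)\\
&-\int_0^{j\sigma}\Big(F(s),\,e^{i(j\sigma-s)\Delta_G}\big(q(j,\cdot)\varphi_j\big)\Big)ds .
\end{align*}
We have $\|\varphi_j\|_{r'}\ls\sigma^{r'}$ for every fixed $r'$, and consequently
\[
\|q(j,\cdot)\varphi_j\|_{2r}\ls\sigma^{2r+n}\|q\|,\qquad\|e_j\varphi_j\|_{2r}\ls\sigma^{2r+n+1}\eta\|q\| .
\]
The first term in Duhamel's formula is $O(\sigma^r\|V_jw(j\sigma)\|_{-r})$, and the integral is $O(\sigma^{3r+n}\|q\|\int_0^{J\sigma}\|F\|_{-r})$. To the second term we apply \eqref{eq:Duh} with $s'=j\sigma$ and $s=j_0\sigma$. By \eqref{eq:Lag}, $\max_{\mathcal B}|Q\Theta|$ is therefore bounded by the right-hand side of \eqref{eq:modelest}.

Finally, all norms on the space of polynomials of degree at most $J$ are equivalent, so
\[
\max_{\mathcal B}|Q|\gs\|Q\|\gs\|q(\cdot/\sigma,\cdot)\| .
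\]
Lemma~\ref{lem:div} completes the proof.\qed

\end{document}
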